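\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\Delta}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{On the log abundance for compact complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an abundance theorem for compact complex threefolds which need not be bimeromorphic to K\"ahler ones. Let $(X,\Delta)$ be a klt pair on such a threefold. If $K_X+\Delta$ is nef and $\Q$-linearly equivalent to an effective divisor with no component of class VII, then it is semi-ample. The corresponding statement is false in dimension four.
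\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The abundance theorem turns a numerical property of the canonical bundle into a fibration, and so completes the bimeromorphic classification of threefolds. It is due to Miyaoka, Kawamata and Keel--Matsuki--McKernan in the projective case \cite{Miy88,Kaw92,KMM94}. In the K\"ahler case it results from work of Demailly--Peternell, Campana--H\"oring--Peternell and Das--Ou \cite{DP03,CHP16,DO22,DO23}; see also \cite{GP24}.

\begin{theorem}\label{thm:known}
Let $(X,\D)$ be a lc pair on a compact K\"ahler threefold. If $K_X+\D$ is nef, then it is semi-ample.
\end{theorem}

Recent preprints extend this to K\"ahler spaces of any dimension \cite{OAI26,HL26}. We will not use them. Our question is how much of Theorem \ref{thm:known} depends on the K\"ahler metric.

The theorem has two halves. The first is non-vanishing, namely $\kappa(K_X+\D)\ge0$. It fails for non-K\"ahler threefolds, see \cite{Mag17} and Example \ref{ex:three}. The second says that one pluricanonical section forces semi-ampleness. Its proof begins with a global minimal model program (MMP), which makes the support of the pluricanonical divisor log canonical. In numerical dimension one, this divisor is then deformed by Hodge theory. In numerical dimension two, sections come from Riemann--Roch, and the sign of the relevant term is fixed by Miyaoka's inequality, a consequence of the Bogomolov--Gieseker inequality and of generic nefness of the cotangent sheaf.

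On an arbitrary compact complex threefold, neither a global MMP nor Miyaoka's inequality is available. We show that the second half of the theorem survives nevertheless. Below, $a(X)$ is the algebraic dimension, and an irreducible compact surface is \emph{of class VII} if its resolution has $b_1=1$ and $\kappa=-\infty$.

\begin{theorem}\label{thm:main}
Let $(X,\D)$ be a klt pair, where $X$ is a normal compact complex threefold. Assume that $K_X+\D$ is nef and that $K_X+\D\sim_\Q D\ge0$. If $a(X)=0$, assume moreover that no component of $D$ is of class VII. Then $K_X+\D$ is semi-ample.
\end{theorem}

We do not know whether the condition on class VII surfaces can be removed, and we do not treat non-K\"ahler lc pairs. The dimension cannot be raised: Example \ref{ex:four} is a smooth fourfold without class VII surfaces whose canonical bundle is nef and effective but not semi-ample.

The case $a(X)>0$ follows from classical methods, in the spirit of \cite{Uen75,Fjt86}. The substance of the theorem is that $a(X)=0$ forces $D=0$. We use two tools for this.

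\begin{enumerate}
\item In place of the MMP, we let $t$ grow past the log canonical threshold and follow the subspaces cut out by the multiplier ideals of $(X,\D+tD)$. As long as $K_X+\D$ is numerically trivial on such a subspace, it is torsion on it, nilpotents included (Proposition \ref{prop:torsion}). This develops Kawamata's argument in numerical dimension one \cite[Section 4]{Kaw92}, see also \cite{LX25}. It uses the method of the injectivity theorems of Koll\'ar, Esnault--Viehweg and Ambro \cite{Kol95,EV92,Amb03}.

\item In place of Miyaoka's inequality, we compare the Riemann--Roch formulas for $\OO$ and for $\Omega^1$, in which $c_2$ occurs with opposite signs. In the absence of meromorphic functions, a pseudoconcavity estimate bounds both Euler characteristics from above. The residue sequence then gives a contradiction (Proposition \ref{prop:RR}). Twisted differential forms were used earlier for non-vanishing problems in \cite{DPS01,LP18}.
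\end{enumerate}

These tools also shorten the K\"ahler case. For a lc K\"ahler pair of numerical dimension two, the reductions in \cite[Sections 7 and 8]{DO23} lead either to a klt pair or to a Mori fiber space. Theorem \ref{thm:main} can therefore replace the theory of orbifold Chern classes in \cite[Sections 3--6]{DO23}.

For manifolds we obtain the following dichotomy.

\begin{corollary}\label{cor:smooth}
Let $X$ be a smooth compact complex threefold with $K_X$ nef which contains no surface of class VII. Then either $\kappa(X)=-\infty$ or $K_X$ is semi-ample. If $\kappa(X)=0$, then a finite \'etale cover of $X$ has trivial canonical bundle.
\end{corollary}

Section \ref{sec:pre} collects preliminaries, and Section \ref{sec:alg} treats the case $a(X)>0$. The two tools are developed in Sections \ref{sec:torsion} and \ref{sec:RR}. Section \ref{sec:proof} contains the proof of the theorem and the examples.

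\section{Preliminaries}\label{sec:pre}

\subsection{Pairs and adjunction}
Boundaries are effective $\Q$-divisors, and $\sim_\Q$ means equality in $\Pic\otimes\Q$. We follow \cite{KM98} for singularities of pairs. The local theory holds for complex spaces, see \cite{Fuj22,DHP22}. This includes the rationality of klt singularities, the negativity lemma, relative Kawamata--Viehweg vanishing and inversion of adjunction.

A line bundle on a compact complex space with a Hermitian form $\omega$ is \emph{nef} if for each $\eps>0$ it has a smooth metric of curvature at least $-\eps\omega$. Pullbacks of nef line bundles are nef. Semi-ampleness on a normal space can be checked after pullback by a proper surjective morphism.

\begin{setup}\label{setup}
Let $(X,\D)$ be a klt pair on a normal compact threefold. Let $D$ be an effective Cartier divisor such that
\[ L:=\OO_X(D)\cong\OO_X(m(K_X+\D)) \]
is nef, where $m>0$. We denote by $\pi\colon Y\to X$ a projective log resolution of $(X,\D+D)$, and write $G=\pi^*D$ and $K_Y+\D_Y=\pi^*(K_X+\D)$.
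\end{setup}

For a component $S$ of $D$, let $r_S>0$ be such that $S$ has coefficient one in $\D+r_SD$. Let $g\colon\widetilde S\to X$ be the minimal resolution of the normalization of $S$. Adjunction gives
\begin{equation}\label{eq:adj}
K_{\widetilde S}+\Theta_S\sim_\Q\left(r_S+\tfrac1m\right)g^*L,
\end{equation}
where $\Theta_S$ is the pushforward of $(\D_Y+r_SG-S_Y)|_{S_Y}$, and $S_Y\subseteq Y$ is the strict transform of $S$. The divisor $\Theta_S$ is effective. If a curve $C\subseteq S$ is not contained in $g(\Supp\Theta_S)$, then $X$ and $S$ are smooth at a general point of $C$, and no other component of $\D+D$ contains $C$. These are statements in codimension two; see \cite[Proposition 4.5]{Kol13} and \cite[Chapter 16]{Kol92}.

\begin{lemma}\label{lem:cover}
In Setup \ref{setup}, there is a generically finite surjection $\rho\colon\widetilde Y\to X$ from a compact manifold with $H^0(\widetilde Y,K_{\widetilde Y})\ne0$. We have $a(\widetilde Y)=a(X)$.
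\end{lemma}

\begin{proof}
The section defining $D$ is a meromorphic $m$-canonical form $\sigma$ on $Y$ with divisor $G-m\D_Y$. Since the pair is klt, $|\sigma|^{2/m}$ is integrable. Let $\widetilde Y$ be a resolution of a component of the cover on which $\sigma$ has an $m$-th root. This root is a square integrable meromorphic $3$-form, so it is holomorphic. The last assertion is \cite[Theorem 3.8]{Uen75}.
\end{proof}

\subsection{Line bundles on compact surfaces}
We use the Enriques--Kodaira classification \cite{BHPV}. In particular, a smooth compact surface with $\kappa=-\infty$ is either of class VII, or projective and birationally ruled.

On each smooth compact surface $S$ we fix a Gauduchon form $\gamma$, that is, a positive $(1,1)$-form with $\partial\bar\partial\gamma=0$ \cite{Gau77}. The \emph{degree} $\deg_SM$ of a line bundle is the integral of its curvature against $\gamma$. Nonzero effective divisors have positive degree.

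Let $M$ be nef, with curvature forms $\theta_\eps\ge-\eps\gamma$. By integrating $(\theta_\eps+\eps\gamma)\wedge\gamma$ and $(\theta_\eps+\eps\gamma)^2$, we get $\deg_SM\ge0$ and $M^2\ge0$. If $\deg_SM=0$, then $\theta_\eps\to0$ as currents, so $M$ has a flat Hermitian metric. We say that a nef line bundle is \emph{flat} on an irreducible compact variety of dimension at most two if it has degree zero on a resolution. This property passes to subvarieties.

\begin{lemma}\label{lem:bounded}
Let $V$ be a vector bundle on a smooth compact surface $S$, and let $c$ be a real number. Then $h^0(V\otimes M)$ is bounded as $M$ runs over the line bundles of degree at most $c$. It is zero if $c\ll0$.
\end{lemma}

\begin{proof}
Give $M$ a metric of constant mean curvature; the constant is proportional to $\deg_SM$. The Bochner formula gives $\sqrt{-1}\Lambda_\gamma\partial\bar\partial|s|^2\ge-c'|s|^2$ for every holomorphic section $s$ of $V\otimes M$. Here $c'$ depends only on $V$ and $c$, and is negative for $c\ll0$. In that case $s=0$ by the maximum principle. In general, the mean value inequality gives $\sup|s|^2\le C\int|s|^2$ with $C$ independent of $M$. For an orthonormal basis $(s_i)$ it follows that $\sum|s_i|^2\le C\operatorname{rank}V$, and we integrate.
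\end{proof}

\begin{lemma}\label{lem:surfRR}
Let $M$ be a line bundle on a smooth compact surface $S$. Assume that $\deg_SM\ge0$, that $M^2\ge0$, and that $M\cdot C\ge0$ for all curves $C$.
\begin{enumerate}
\item If $\kappa(M)\le0$, then $M^2=0$ and $K_S\cdot M\ge0$.
\item If $\kappa(M)\ge1$ and $M^2=0$, then $M\sim_\Q\varphi^*H$, where $\varphi$ is a fibration onto a curve and $\deg H>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), both $h^0(kM)$ and $h^2(kM)=h^0(K_S-kM)$ are bounded for $k\ge0$, and we apply Riemann--Roch. In (2), write $|kM|=|P|+F$, where $P\neq0$ is the moving part. Then $M\cdot P=0$, so $P^2=P\cdot F=0$. Thus $|P|$ defines a fibration onto a curve and $F$ is vertical. Zariski's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:kappa0}
Let $S$ be a smooth compact surface with $\kappa(S)\ge0$, and let $M\ne0$ be an effective nef divisor. Then $\kappa(K_S+M)\ge1$.
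\end{lemma}

\begin{proof}
We may assume that $\kappa(S)=0$. The image $M'$ of $M$ on the minimal model $S'$ is nonzero, and $M'^2\ge0$. A pluricanonical divisor of $S$ contains all exceptional curves, so $\kappa(K_S+M)\ge\kappa(M')$. After an \'etale cover, $S'$ is a K3 surface, a torus or a primary Kodaira surface. A multiple of $M'$ moves in each case: by Riemann--Roch, by the theorem of the square, or because all curves are fibers.
\end{proof}

\subsection{Hodge theory}\label{subsec:hodge}
Let $Z$ be a compact snc surface whose components are K\"ahler. The Mayer--Vietoris resolution gives $H^i(Z,\Q)$ a functorial mixed Hodge structure with $\mathrm{Gr}_F^0H^i=H^i(Z,\OO_Z)$, see \cite{PS08}. The construction only uses the Hodge decomposition of each stratum, so the K\"ahler classes of the components need not be compatible. It also applies when $Z$ is locally a finite quotient of an snc surface and its strata are K\"ahler orbifolds. In particular, the map
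\begin{equation}\label{eq:DB}
H^1(Z,\C)\to H^1(Z,\OO_Z)
\end{equation}
is surjective. It is also surjective for every smooth compact surface, K\"ahler or not \cite[Section IV.2]{BHPV}.

\begin{lemma}\label{lem:hodge}
Let $Z$ be a compact snc surface with K\"ahler components, and let $Z'$ be a union of components of $Z$.
\begin{enumerate}
\item If a line bundle has zero rational Chern class on each component, then it has zero rational Chern class on $Z$.
\item A class $\alpha\in H^1(Z',\Q)$ extends to $Z$ if its image in $H^1(Z',\OO_{Z'})$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
In a mixed Hodge structure of weights at most one, a rational class lying in $F^1$ is zero. Apply this to $W_1H^2(Z)$ for (1), and to the cokernel of $H^1(Z)\to H^1(Z')$ for (2).
\end{proof}

\section{Threefolds with meromorphic functions}\label{sec:alg}

This section deals with the easier part of Theorem \ref{thm:main}.

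\begin{proposition}\label{prop:alg}
In Setup \ref{setup}, if $a(X)>0$, then $L$ is semi-ample.
\end{proposition}

We use two facts on algebraic reductions \cite[Theorems 12.1 and 12.4]{Uen75}. Every line bundle on the total space has Iitaka dimension at most zero on a very general fiber. If the general fiber is a curve, then it is elliptic.

\begin{proof}
\emph{Case 1: $a(X)=3$.} We take $Y$ projective. Write $\D_Y=\D^+-\D^-$ with $\D^{\pm}$ effective and without common components. By \cite{KMM94}, the klt pair $(Y,\D^+)$ has a good minimal model $Y'$. On a common resolution we obtain, omitting pullbacks,
\[\tfrac1mL+\D^-\sim_\Q P+F.\]
Here $P$ is semi-ample and comes from $Y'$, while $F\ge0$ is exceptional over $Y'$. The negativity lemma over $X$ gives $F\ge\D^-$. Since $L$ is nef, the negativity lemma over $Y'$ gives $F\le\D^-$. Hence $L$ is semi-ample.

\emph{Case 2: $a(X)=2$.} By flattening, as in \cite[Lemma 2.1]{DO23}, we may assume that the algebraic reduction is a morphism $f\colon Y\to Z$ onto a smooth projective surface, and that $f$ and $\pi$ factor through a normal model $Y_1$ which is equidimensional over $Z$. No divisor dominates $Z$. Blowing up $Z$, we may assume that the $j$-invariant is a morphism $j\colon Z\to\PP^1$, and that $f$ is smooth outside an snc curve which contains the images of $G$ and $\D_Y$.

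Zariski's lemma over the general point of each curve of $Z$, applied on $Y_1$, shows that $G=f^*G_Z$ for a $\Q$-divisor $G_Z$. This divisor is nef. Indeed, if a surface in $Y$ dominates a curve $C$, then the degree of $G$ on its resolution has the sign of $G_Z\cdot C$.

For a curve $C\subseteq Z$, let $1-b_C$ be the lc threshold of $f^*C$ for $(Y,\D_Y)$ over the general point of $C$. Then $B=\sum b_CC$ has snc support and coefficients less than one. We have Kodaira's formula
\begin{equation}\label{eq:cbf}
\tfrac1mG_Z\sim_\Q K_Z+B+\tfrac1{12}j^*(\infty).
\end{equation}
Let us check that it needs no K\"ahler hypothesis. Over the smooth locus, the modular discriminant $\delta$ trivializes the twelfth power of the Hodge bundle. With $\sigma$ as in Lemma \ref{lem:cover}, write $\sigma^{12}=f^*\eta\otimes\delta^m$, where $\eta$ is a $12m$-canonical form. Up to logarithmic factors, the fiber integral of $|\sigma|^{2/m}$ is $|\eta|^{1/(6m)}(1+|j|)^{-1/6}$. Let $z$ be a local equation of $C$. We test the integrability of $|z|^{-2c}|\sigma|^{2/m}$ on $Y$ and on $Z$. This shows that $\eta$ is meromorphic, and that
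\[
1-b_C+\tfrac1m\operatorname{ord}_CG_Z=1+\tfrac1{12m}\operatorname{ord}_C\eta+\tfrac1{12}\operatorname{ord}_Cj^*(\infty),
\]
which is \eqref{eq:cbf}.

Write $B=B^+-B^-$. Replacing $\infty$ by a general point, we see that $\frac1mG_Z+B^-$ is the adjoint divisor of a klt surface pair. So it has a Zariski decomposition $P+F$ with $P$ semi-ample, and $F\le B^-$ because $G_Z$ is nef. Each component of $f^*B^-$ either has negative coefficient in $\D_Y$ or is exceptional over $Y_1$. Hence
\[f^*(B^--F)\sim_\Q f^*P-\tfrac1mG\]
is effective, $\pi$-exceptional and $\pi$-nef. It is zero by the negativity lemma, and $L$ is semi-ample.

\emph{Case 3: $a(X)=1$.} Take $\rho\colon\widetilde Y\to X$ as in Lemma \ref{lem:cover}, with holomorphic algebraic reduction $f\colon\widetilde Y\to Z$. A very general fiber has nonnegative Kodaira dimension, and $K_{\widetilde Y}+\rho^*D$ has Iitaka dimension at most zero on it. By Lemma \ref{lem:kappa0}, $\rho^*D$ is vertical.

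For $z\in Z$, let $c$ be minimal such that $E=cf^*z-\rho^*D$ is effective near the fiber. If $E\ne0$ there, then some component $S$ of the fiber meets $E$ without lying in it. Then $\rho^*D$ has negative degree on a resolution of $S$, which is impossible (compare \cite[Section 2]{HL26}). So $\rho^*D$ is the pullback of an effective $\Q$-divisor on $Z$, and $L$ is semi-ample.
\end{proof}

\section{Torsion along multiplier ideals}\label{sec:torsion}

We work in Setup \ref{setup}, and we assume in this section that no component of $D$ is of class VII. For $t\ge0$, let $W_t\subseteq X$ be the subspace defined by the multiplier ideal
\[\J_t=\pi_*\OO_Y(-\lfloor\D_Y+tG\rfloor).\]
These subspaces increase with $t$, and they jump at a discrete set of rational numbers. Since $(X,\D)$ is klt, we have $W_0=\emptyset$, and $W_k=kD$ for every integer $k>0$. We aim at the following statement.

\begin{proposition}\label{prop:torsion}
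If $L$ is flat on every irreducible component of $W_t$, then $L|_{W_t}$ is torsion in $\Pic(W_t)$.
\end{proposition}

\subsection{Non-K\"ahler components}
The components to which Hodge theory does not apply directly turn out to be isolated.

\begin{lemma}\label{lem:kodaira}
Let $S$ be a component of $D$ on which $L$ is flat, and assume that $\widetilde S$ is not K\"ahler. Then $X$ and $S$ are smooth along $S$, no other component of $\D+D$ meets $S$, and $L|_S$ is torsion.
\end{lemma}

\begin{proof}
We have $\kappa(\widetilde S)\ge0$. Taking degrees in \eqref{eq:adj}, we see that $\Theta_S=0$ and that $K_{\widetilde S}$ is torsion. So $\widetilde S$ is a Kodaira surface. It has no contractible curve, hence it is the normalization of $S$.

As $\Theta_S=0$, both $X$ and $S$ are smooth at all but finitely many points of $S$, and no other component of $\D+D$ meets $S$ in a curve. The divisor $D$ is Cohen--Macaulay, hence locally connected in codimension one. So $D$ is a multiple of $S$ near $S$. Thus $S$ is $\Q$-Cartier and meets no other component of $\D$. It is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}, hence normal, hence smooth.

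By inversion of adjunction, $(X,S)$ is plt. In the local index-one cover of $S$ at a point $x$, the preimage of $S$ is therefore normal. It is \'etale over the simply connected punctured germ $S\setminus\{x\}$, so the cover is trivial. Hence $S$ is Cartier and $X$ is smooth at $x$. The last assertion follows from \eqref{eq:adj}.
\end{proof}

\subsection{The log canonical case}
The next lemma is a form of abundance for slc surfaces \cite[Chapter 12]{Kol92}. Our surface need not be projective, so we recall the gluing argument, which follows \cite{Fuj00}.

\begin{lemma}\label{lem:lc}
Let $W$ be a connected component of $W_t$ near which $(X,\D+tD)$ is lc. If $L$ is flat on each irreducible component of $W$, then $L|_W$ is torsion.
\end{lemma}

\begin{proof}
Define a boundary $\Gamma$ on $Y$ as follows. Truncate the coefficients of the strict transform of $\D+tD$ at one. Add the exceptional components of $G$ with coefficient one, and the other exceptional divisors with a coefficient slightly less than one. The pair $(Y,\Gamma-\eps G)$ is klt, and $G$ is trivial over $X$. By \cite[Theorem 1.4]{DHP22}, a $(K_Y+\Gamma)$-MMP for the projective morphism $\pi$ ends with a $\Q$-factorial dlt model $\mu\colon(X',\Gamma')\to X$.

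Over a neighborhood of $W$, this model is crepant for $K_X+\D+tD$ by the negativity lemma. Let $T=\bigcup T_i$ be the part of $\lfloor\Gamma'\rfloor$ over this neighborhood. Relative vanishing gives $\mu_*\OO_T=\OO_W$. So $T$ is connected, and it suffices to show that $(K_{X'}+\Gamma')|_T$ is torsion.

Adjunction gives dlt pairs $(T_i,\Theta_i)$ with $K_{T_i}+\Theta_i$ flat. Suppose that a resolution of some $T_i$ has $\kappa\ge0$. Then $\Theta_i=0$, $K_{T_i}$ is torsion, and $T=T_i$, so we are done. Otherwise all the $T_i$ are projective. By abundance for surfaces, there are an even integer $n$ and generators $\sigma_i$ of $\OO_{T_i}(n(K_{T_i}+\Theta_i))$. The surface $T$ is $S_2$ and nodal in codimension one. So it suffices to rescale powers of the $\sigma_i$ in such a way that their residues agree on the double curves. By \cite[Proposition 12.3.1]{Kol92}, each $\lfloor\Theta_i\rfloor$ is either connected or the union of two disjoint sections of a ruling.

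Suppose that some $T_i$ contains a triple point of $T$. Then $\lfloor\Theta_i\rfloor$ is a chain or a cycle of rational curves. By the residue theorem, $\sigma_i$ has the same iterated residue at all of its triple points. The neighbors of $T_i$ contain triple points as well, hence so do all components. We normalize all iterated residues to be one, and then the $\sigma_i$ glue.

If there is no triple point, then $T$ is a chain or a cycle of surfaces. A chain gives no obstruction. In a cycle, the ruling of $T_i$ identifies its two double curves together with the two residues of $\sigma_i$. The obstruction is then the scalar by which an automorphism of a klt curve pair $(C,\Theta_C)$ acts on a generator of $\OO_C(n(K_C+\Theta_C))$. Either $C$ is elliptic, or $C=\PP^1$ with at least three marked points. In both cases the scalar is a root of unity.
\end{proof}

\subsection{Crossing a jumping number}
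We need an injectivity theorem for a compact divisor in an open manifold.

\begin{lemma}\label{lem:inj}
Let $U$ be a three-dimensional complex manifold, let $A$ be an effective divisor with compact support, and let $\Sigma\le A$ be reduced. Let $\Gamma$ be a $\Q$-divisor with coefficients in $[0,1)$, and let $\N\sim_\Q\Gamma$ be a line bundle. Assume the following.
\begin{enumerate}
\item $\Sigma$ and $\Gamma$ have no common component, and $\Supp(\Sigma+\Gamma)$ is snc and contains $\Supp A$.
\item Either $\Sigma$ has K\"ahler components, or it is smooth and disjoint from $\Gamma$.
\end{enumerate}
Then every section of $\omega_A\otimes\N$ over $A-\Sigma$ extends to $A$.
\end{lemma}

\begin{proof}
The kernel of the restriction to $A-\Sigma$ is $\omega_\Sigma\otimes\N$. By Serre duality on $A$ and $\Sigma$, it suffices to show that $H^1(A,\N^{-1})\to H^1(\Sigma,\N^{-1})$ is surjective.

Let $p$ be the normalized cyclic cover of $U$ defined by an isomorphism $\N^n\cong\OO_U(n\Gamma)$, with $n\ge2$. Then $\N^{-1}$ is an eigensheaf of $p_*\OO$. Let $\mathcal C\subseteq\N^{-1}$ be the corresponding eigensheaf of $p_*\C$. Its stalks vanish along $\Supp\Gamma$. So (1) gives $H^1(A,\mathcal C)=H^1(\Sigma,\mathcal C)$. By (2), the map \eqref{eq:DB} is surjective for $p^{-1}(\Sigma)$. Taking eigenspaces, we see that $H^1(\Sigma,\mathcal C)\to H^1(\Sigma,\N^{-1})$ is surjective. This map factors through $H^1(A,\N^{-1})$.
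\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
We argue by induction on the jumping numbers. So let $t$ be a jumping number, and assume that $L$ is torsion on $W_{t-\eps}$ for $0<\eps\ll1$. Let $W$ be a connected component of $W_t$, and let $W'=W\cap W_{t-\eps}$. If $W'$ is empty, then Lemma \ref{lem:lc} applies. Assume that it is not, and put $s=t+\frac1m$.

We choose $\pi$ so that the reduced preimages $Z$ of $W$ and $Z'$ of $W'$ are divisors, and so that $\pi$ is an isomorphism near the surfaces of Lemma \ref{lem:kodaira}. Exceptional divisors are projective. So either $Z$ has K\"ahler components, or $Z=Z'$ is one of those surfaces.

\emph{Step 1.} We construct a line bundle $L_s\sim_\Q sL$ on a neighborhood $U$ of $W$ which is trivial on $W'$. We shrink $U$ freely.

By Lemma \ref{lem:hodge}(1) or Lemma \ref{lem:kodaira}, the rational Chern class of $\pi^*L$ vanishes on $Z$, hence on $\pi^{-1}(U)$. Since $X$ has rational singularities, we have $R^1\pi_*\OO_Y=0$, and then $R^1\pi_*\Z=0$ by the exponential sequence. It follows that $L|_U\sim_\Q\exp(\xi)$ for some $\xi\in H^1(U,\OO_U)$. It also follows that
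\[H^1(W,\Q)=H^1(Z,\Q),\qquad H^1(W',\Q)=H^1(Z',\Q).\]
As $L|_{W'}$ is torsion, $\xi|_{W'}$ is the image of a class $\alpha\in H^1(W',\Q)$. This class extends to $W$, by Lemma \ref{lem:hodge}(2) or because $Z=Z'$. Hence it extends to $U$. Subtracting the extension from $\xi$ changes $\exp(\xi)$ by a torsion bundle, so we may assume that $\xi|_{W'}=0$. We set $L_s=\exp(s\xi)$.

\emph{Step 2.} We show that $H^0(W,L_s)\to H^0(W',L_s)$ is surjective.

Over $U$, put $B=\D_Y+tG$, and write $\lfloor B\rfloor=A-P$ with $A$ and $P$ effective and without common components. Then $A$ is supported on $Z$, and $P$ is exceptional. Let $\Sigma$ be the sum of the components whose coefficient in $B$ is a positive integer. We have
\[\pi_*\OO_Y(P-A)=\J_t,\qquad\pi_*\OO_Y(P-A+\Sigma)=\J_{t-\eps},\]
and $R^1\pi_*\OO_Y(P-A)=0$ by relative vanishing. Therefore
\begin{equation}\label{eq:push}
\pi_*\OO_A(P)=\OO_W,\qquad\OO_{W'}\subseteq\pi_*\OO_{A-\Sigma}(P).
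\end{equation}
Since $K_Y+B\sim_\Q s\pi^*L$, the line bundle
\[\N=\pi^*L_s\otimes\OO_Y(P-A-K_Y)\]
is $\Q$-linearly equivalent to the fractional part $\Gamma=\{B\}$. Moreover $\omega_A\otimes\N=\pi^*L_s\otimes\OO_A(P)$. Now Lemma \ref{lem:inj} and \eqref{eq:push} give the surjectivity.

\emph{Step 3.} Extend a generator of $L_s|_{W'}$ to a section over $W$. The bundle $L_s$ has degree zero on each irreducible component of $W$. So on each reduced component, the section vanishes either everywhere or nowhere. Since $W$ is connected and $W'\neq\emptyset$, it vanishes nowhere. Thus $L_s|_W$ is trivial, and $L|_W$ is torsion.
\end{proof}

\section{Upper bounds on Euler characteristics}\label{sec:RR}

This section is independent of the previous two. Its notation is as follows.

\begin{setup}\label{setup2}
Let $Y$ be a smooth compact threefold with $a(Y)=0$. Let $G=\sum m_jS_j$ be an effective divisor with connected snc support. Assume that $\OO_Y(G)$ is nef on every component of $G$, and that it is not flat on all of them.
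\end{setup}

\begin{proposition}\label{prop:RR}
In Setup \ref{setup2}, assume that $K_Y\sim_\Q F\ge0$, where $F+G$ has snc support. Then there is no nonempty set $\mathcal B$ of components of $G$ with the following two properties.
\begin{enumerate}
\item $\kappa(S,G|_S)\ge1$ for all $S\in\mathcal B$.
\item $G\cdot S\cdot S'=0$ for all $S\in\mathcal B$ and all components $S'\notin\mathcal B$ of $G$.
\end{enumerate}
\end{proposition}

\subsection{Pseudoconcavity}
The following estimate takes the place of the vanishing theorem of \cite{DP03}. It matters that it holds for every vector bundle.

\begin{lemma}\label{lem:concave}
In Setup \ref{setup2}, for every vector bundle $V$ on $Y$ we have
\[\chi(Y,V(kG))=-h^1(Y,V(kG))+O(1)\qquad(k\to+\infty).\]
\end{lemma}

\begin{proof}
Since $a(Y)=0$, linearly independent sections of a vector bundle are independent at a general point. So $h^0$ is at most the rank, and so is $h^3$ by Serre duality. It remains to bound $h^2$. With $V'=V^*\otimes K_Y$, we have
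\[h^2(V(kG))=h^1(V'(-kG))\le h^1(V')+h^0(V'|_{kG}).\]

Write $\deg_i$ for the degree on $S_i$, and call $S_i$ flat if $\deg_iG=0$. Let $\ell_i$ be the distance in the dual graph from $S_i$ to the set of components which are not flat. For a rational number $0<\eps\ll1$, the divisor $E=\sum(1-\eps^{\ell_j})m_jS_j$ is effective. For flat $S_i$ we have
\[\deg_iE=\sum_{j\ne i}(\eps^{\ell_i}-\eps^{\ell_j})\,m_j\deg_iS_j<0,\]
because $S_i$ has a neighbor $S_j$ with $\ell_j=\ell_i-1$.

By Lemma \ref{lem:bounded}, there is $c$ such that $H^0(S_i,V'(-N))=0$ for every divisor $N$ with $\deg_iN>c$. Replace $E$ by a large integral multiple, and then choose $k_0\gg0$. We obtain $k_0G\ge E$ and
\[\deg_i(kG-E+N)>c\qquad\text{for all } i,\quad k\ge k_0,\quad 0\le N\le G.\]
For any effective divisor $N$, the kernel of $H^0(V'|_{N+S_i})\to H^0(V'|_N)$ is $H^0(S_i,V'(-N))$. Adding one component at a time, we get
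\[h^0(V'|_{kG-E})\le h^0(V'|_{k_0G-E}).\]
Passing from $kG-E$ to $kG$ takes a number of steps independent of $k$. Each of them contributes a bounded amount, by Lemma \ref{lem:bounded} again.
\end{proof}

Define a bilinear form on $\Pic(Y)$ and a rational number by
\[q(M,M')=M\cdot M'\cdot G,\qquad \tau=\tfrac1{12}(K_Y^2+c_2(Y))\cdot G.\]

\begin{lemma}\label{lem:signs}
In Setup \ref{setup2}, we have $M\cdot G^2=0$ and $q(M,M)\le0$ for all $M\in\Pic(Y)$. Moreover
\[h^1(Y,\Omega^1_Y(kG))\le-q(K_Y,K_Y)\,k+O(1).\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:concave}, the polynomial
\[
\chi(M+kG)=\tfrac{k^3}6G^3+\tfrac{k^2}4(2M-K_Y)\cdot G^2+k\left(\tfrac12q(M,M-K_Y)+\tau\right)+\chi(M)
\]
is bounded from above for $k\geq0$. We have $G^3=\sum m_j(G|_{S_j})^2\ge0$, so $G^3=0$. Replacing $M$ by all its positive and negative multiples, we find first that $M\cdot G^2=0$, and then that $q(M,M)\le0$. Taking $M=0$ gives $\tau\le0$.

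The term of degree two in $\mathrm{ch}(\Omega^1_Y)\,\mathrm{td}(Y)$ is $\frac14K_Y^2-\frac34c_2(Y)$. Hence
\[\chi(\Omega_Y^1(kG))=\bigl(q(K_Y,K_Y)-9\tau\bigr)k+\chi(\Omega^1_Y).\]
The last assertion follows from $\tau\le0$ and Lemma \ref{lem:concave}.
\end{proof}

\subsection{Numerical contractions}
The number $-q(K_Y,K_Y)$ accounts for families of $(-1)$-curves. We cannot contract these in $Y$, but it is enough to do so numerically.

\begin{lemma}\label{lem:lattice}
Let $q$ be a negative semidefinite symmetric bilinear form on an abelian group $\Lambda$. Let $K,S_1,\dots,S_r\in\Lambda$, and let $d_1,\dots,d_r\ge0$ be real numbers. Assume the following.
\begin{enumerate}
\item A positive multiple of $K$ is a nonnegative combination of the $S_j$.
\item $q(K+S_j,S_j)\ge-2d_j$ for all $j$.
\item $q(\Lambda,S_j)\subseteq d_j\Z$ whenever $d_j>0$.
\end{enumerate}
Then there is a set $I$ of indices such that the matrix $(q(S_i,S_j))_{i,j\in I}$ is negative definite and $-q(K,K)\le\sum_{j\in I}d_j$.
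\end{lemma}

\begin{proof}
We use induction on $r$. If $q(K,S_j)\ge0$ for all $j$, then $q(K,K)\ge0$, and we take $I=\emptyset$. Otherwise, say $q(K,S_1)<0$. By semidefiniteness, $q(S_1,S_1)<0$. Then (2) and (3) force $d_1>0$ and $q(K,S_1)=q(S_1,S_1)=-d_1$.

The orthogonal projection $M'=M+d_1^{-1}q(M,S_1)S_1$ maps $\Lambda$ to itself. It satisfies
\[S_1'=0,\qquad K'=K-S_1,\qquad q(K',K')=q(K,K)+d_1.\]
For $j\ge2$, put $n=q(S_j,S_1)/d_1\in\Z$. Then
\[q(K'+S_j',S_j')=q(K+S_j,S_j)+n(n-1)d_1,\qquad q(M,S_j')=q(M',S_j).\]
So $K',S_2',\dots,S_r'$ satisfy the hypotheses with the same $d_j$. If $I'$ is the set given by induction, then $I=I'\cup\{1\}$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RR}]
Let $R=S_1+\dots+S_r$ be the reduced support of $F+G$. On each $S_j$, the bundle $\OO_Y(G)$ is nef or effective, and it is nonnegative on every curve. Its square is zero by Lemma \ref{lem:signs}. So Lemma \ref{lem:surfRR} applies.

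If $\kappa(G|_{S_j})\le0$, put $d_j=0$. Then $q(K_Y+S_j,S_j)=K_{S_j}\cdot G\ge0$. Otherwise $G|_{S_j}\sim_\Q\varphi_j^*H_j$, and we put $d_j=\deg H_j>0$. If $C_j$ is a general fiber of $\varphi_j$, then
\[q(M,S_j)=d_j\,M\cdot C_j,\qquad q(K_Y+S_j,S_j)=d_j\deg K_{C_j}\ge-2d_j.\]
Thus Lemma \ref{lem:lattice} applies to $\Lambda=\Pic(Y)$ and gives a set $I$.

Twist the residue sequence
\[0\to\Omega^1_Y\to\Omega^1_Y(\log R)\to\bigoplus_j\OO_{S_j}\to0\]
by $kG$. The middle term has at most three independent sections, since $a(Y)=0$. Hence
\[\sum_jh^0(S_j,kG)\le3+h^1(\Omega^1_Y(kG)).\]
For divisible $k$, the left side is $k\sum d_j+O(1)$. By Lemma \ref{lem:signs},
\[\sum_{j=1}^rd_j\le-q(K_Y,K_Y)\le\sum_{j\in I}d_j.\]
So $I$ contains every index with $d_j>0$.

Suppose that $\mathcal B$ exists, and let $G_{\mathcal B}$ be the part of $G$ supported on it. By (1), all its indices lie in $I$, so $q(G_{\mathcal B},G_{\mathcal B})<0$. By (2), we have $q(G_{\mathcal B},G_{\mathcal B})=G_{\mathcal B}\cdot G^2=0$. This is a contradiction.
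\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Surface pairs which are not log canonical}
The pairs $(\widetilde S,\Theta_S)$ in \eqref{eq:adj} need not be lc, and abundance can fail for them. The surfaces responsible for this are well known, compare \cite{Sak83}. The next lemma shows that the conclusion of Proposition \ref{prop:torsion} rules out such a failure.

\begin{lemma}\label{lem:sakai}
Let $S$ be a smooth compact surface which is not of class VII. Let $\Theta=\sum\theta_iC_i$, with the $\theta_i$ positive and rational, and put $Z=\sum(\lceil\theta_i\rceil-1)C_i$. Assume that $M=K_S+\Theta$ is nef and not flat, and that $M|_Z$ is torsion. Then $\kappa(M)\ge1$.
\end{lemma}

\begin{proof}
If $\kappa(S)\ge0$, then $M$ is $\Q$-effective, and Lemma \ref{lem:kappa0} gives $\kappa(M)\ge\kappa(K_S+M)\ge1$. So we may assume that $S$ is projective and birationally ruled. Suppose that $\kappa(M)\le0$. By Lemma \ref{lem:surfRR} we have $M^2=K_S\cdot M=\Theta\cdot M=0$.

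Contract $M$-trivial $(-1)$-curves as long as possible. We get $\psi\colon S\to S'$ with $M=\psi^*M'$ and $M'=K_{S'}+\Theta'$. No fiber of a ruling is $M'$-trivial, since $M'$ would then be proportional to it and $K_{S'}\cdot M'<0$. Hence $M'$ is positive on every $K_{S'}$-negative extremal ray, and $K_{S'}+cM'$ is nef for $c\gg0$. This class is orthogonal to $M'$. By the Hodge index theorem, $-K_{S'}$ is numerically a multiple of $M'$, and the multiple is positive since $K_{S'}$ is not nef. Thus
\[K_{S'}^2=0,\qquad \Theta'\equiv-\theta K_{S'}\ \text{ with }\theta>1,\]
and all components of $\Theta'$ are $K_{S'}$-trivial.

If $\kappa(-K_{S'})=1$, then $K_{S'}$ and $\Theta'$ are pullbacks under the anticanonical fibration, and $\kappa(M)=1$. So this does not happen. The surface $S'$ is either rational, or the projectivization of a semistable bundle on an elliptic curve. By \cite{Ati57}, three cases remain.
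\begin{enumerate}
\item $S'=\PP(\OO\oplus\eta)$, with $\eta$ of degree zero and infinite order. The only $K_{S'}$-trivial curves are two disjoint sections $C_1$ and $C_2$, and $C_1+C_2\sim-K_{S'}$.
\item $S'$ comes from the nonsplit extension of $\OO$ by $\OO$. The only $K_{S'}$-trivial curve is a section $C$, and $E:=2C\sim-K_{S'}$.
\item $S'$ is rational. By Riemann--Roch there is $E\in|-K_{S'}|$, and $\kappa(E)=0$.
\end{enumerate}

In case (1), one of the sections, say $C_1$, has coefficient $\theta_1>1$ in $\Theta'$. Then $M'|_{C_1}=(\theta_1-1)C_1|_{C_1}$ is not torsion. But $Z$ contains the strict transform of $C_1$, a contradiction.

In cases (2) and (3) we have $\Theta'=\theta E$. Define an integral divisor $E_S$ by $K_S+E_S=\psi^*(K_{S'}+E)\sim0$. Then $\Theta=E_S+(\theta-1)\psi^*E$, and $E_S\le0$ away from $\Supp\psi^*E$. Hence $Z\ge E_S$, and
\[h^2(\OO_S(-Z))=h^0(K_S+Z)\ge1.\]
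The map $H^1(\OO_S)\to H^1(\OO_Z)$ is injective, because in case (2) the curve $Z$ contains a section. As $H^2(\OO_S)=0$, we get $h^1(\OO_Z)\ge h^1(\OO_S)+1$.

For $k$ large and divisible, $kM$ is trivial on $Z$, and $H^2(kM-Z)=H^2(kM)=0$. Therefore
\[h^0(kM)=\chi(\OO_S)+h^1(kM)\ge\chi(\OO_S)+h^1(\OO_Z)\ge2,\]
which contradicts $\kappa(M)\le0$.
\end{proof}

\subsection{Algebraic dimension zero}
We distinguish two cases, which correspond to the numerical dimensions one and two of the K\"ahler theory. In both lemmas we are in Setup \ref{setup}, and no component of $D$ is of class VII.

\begin{lemma}\label{lem:nu1}
If $D\ne0$ and $L$ is flat on every component of $D$, then $a(X)>0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:torsion}, $L|_{kD}$ is torsion for every $k$. The kernel of $\Pic(kD)\to\Pic(D_{\rm red})$ is a vector space, so the order does not depend on $k$. Replacing $D$ by a multiple, we may assume that $L|_{kD}$ is trivial for all $k$.

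The map $H^0(\OO_{kD})\to H^0(\OO_D)$ is nonzero, and its kernel is $H^0(L^{-1}|_{(k-1)D})\cong H^0(\OO_{(k-1)D})$. Hence $h^0(\OO_{kD})\ge k$. The sequence
\[0\to\OO_X\to L^k\to L^k|_{kD}\to0\]
gives $h^0(L^k)\ge k-h^1(\OO_X)$.
\end{proof}

\begin{lemma}\label{lem:nu2}
If $L$ is not flat on some component of $D$, then $a(X)>0$.
\end{lemma}

\begin{proof}
Assume that $a(X)=0$. Call a component $S$ of $D$ \emph{mobile} if $\kappa(\widetilde S,g^*L)\ge1$, and call a curve $C$ \emph{positive} if $L\cdot C>0$. If $S$ is not mobile, then Lemma \ref{lem:surfRR}(1) and \eqref{eq:adj} give $\Theta_S\cdot g^*L=0$. By the properties of $\Theta_S$ recalled after \eqref{eq:adj}, we obtain the following.
\begin{itemize}
\item[($*$)] Let $C$ be a positive curve on a component $S$ which is not mobile. Then $X$ and $S$ are smooth at a general point of $C$, and no other component of $\D+D$ contains $C$.
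\end{itemize}

\emph{Step 1.} We show that no component is mobile. Take $\rho\colon\widetilde Y\to X$ as in Lemma \ref{lem:cover}, such that the sum of $\rho^*D$ and of an effective canonical divisor has snc support. Let $\mathcal B$ be the set of components of $\rho^*D$ whose image is either a mobile component, or a positive curve lying on a mobile component. The bundle $\rho^*L$ has positive Iitaka dimension on each of them.

Let $T\in\mathcal B$, and let $T'$ be another component of $\rho^*D$ with $\rho^*L\cdot T\cdot T'\neq0$. Then $\rho(T')$ contains a positive curve which lies on a mobile component. Either $\rho(T')$ is this curve, or it is a component of $D$, which is mobile by ($*$). So $T'\in\mathcal B$. Proposition \ref{prop:RR}, applied to the connected components of $\rho^*D$, now shows that $\mathcal B$ is empty.

\emph{Step 2.} We find a mobile component. Among the components of $D$ on which $L$ is not flat, choose $S$ with $r=r_S$ minimal. Let $t=r-\eps$ with $0<\eps\ll1$.

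By this choice, $L$ is flat on every surface contained in $W_t$. A positive curve $C\subseteq\Supp D$ lies on a component on which $L$ is not flat, and this component has coefficient less than one in $\D+tD$. By Step 1 and ($*$), the pair $(X,\D+tD)$ is klt at a general point of $C$. So $W_t$ contains no positive curve. By Proposition \ref{prop:torsion}, $L|_{W_t}$ is torsion.

Let $C\subseteq\widetilde S$ be a curve with coefficient $\theta>1$ in $\Theta_S$. Its strict transform on $S_Y$ lies on a divisor with coefficient $\theta$ in $\D_Y+rG$. Along this divisor, local sections of $\J_t$ vanish to order at least $\lceil\theta\rceil-1$. Hence $g$ maps the subspace $Z$ of Lemma \ref{lem:sakai}, formed with $\Theta_S$, into $W_t$. So $g^*L|_Z$ is torsion, and Lemma \ref{lem:sakai} shows that $S$ is mobile. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
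Replacing $D$ by a multiple, we are in Setup \ref{setup}. If $a(X)>0$, we apply Proposition \ref{prop:alg}. If $a(X)=0$, then $D=0$ by Lemmas \ref{lem:nu1} and \ref{lem:nu2}, so $K_X+\D$ is torsion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Apply Theorem \ref{thm:main} with $\D=0$. A semi-ample line bundle of Iitaka dimension zero is torsion, so it becomes trivial on a cyclic \'etale cover.
\end{proof}

\subsection{Two examples}
We finally show that the effectivity and the dimension are both needed.

\begin{example}[cf.\ \cite{Mag17}]\label{ex:three}
Let $T$ be a two-dimensional complex torus with an automorphism which acts on $H^0(K_T)$ by a scalar of infinite order. This scalar has modulus one. The suspension of the automorphism over an elliptic curve is a threefold whose canonical bundle is Hermitian flat, hence nef, but not torsion. Each surface in it is a fiber or maps onto the elliptic curve, so none is of class VII.
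\end{example}

\begin{example}\label{ex:four}
We adapt a construction of Wilson \cite{Wil81}. Let $\mathcal T\to\PP^1$ be the twistor family of a flat real $4$-torus. Its relative canonical bundle is the pullback of $\OO_{\PP^1}(-2)$.

Let $Z_0=\PP(\OO\oplus\eta)$ over an elliptic curve $E$, with $\eta$ of degree zero and infinite order. The divisor $N=-K_{Z_0}$ is nef, effective and nonzero, and $\kappa(N)=0$. Fix a double cover $E\to\PP^1$, and let $F$ be the pullback of $\OO_{\PP^1}(1)$ to $Z_0$. The system $|4N+4F|$ is free, and it induces the complete system of degree eight on each fiber of $Z_0\to E$. Let $h\colon Z\to Z_0$ be the double cover branched along a general member. Then $K_Z=h^*(N+2F)$.

The canonical bundle of the smooth fourfold $X=Z\times_{\PP^1}\mathcal T$ is therefore the pullback of $N$. It is nef and effective, but not semi-ample.

Each fiber of $Z\to E$ is a double cover of $\PP^1$ with at least six simple branch points, so $Z$ contains no rational curve. A surface of class VII in $X$ would thus lie in a fiber of $X\to Z$. This is impossible, as these fibers are tori.
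\end{example}

\end{document}
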